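\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\PP{\mathbb P}
\def\cJ{\mathcal J}\def\cN{\mathcal N}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{On the Hilbert property for quotients of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Corvaja--Zannier conjecture on the Hilbert property for all simply connected varieties with trivial canonical bundle that are birational to a finite quotient of an abelian variety. This covers generalised Kummer varieties, and Calabi--Yau quotients of any dimension. We also prove it for all rationally connected quotients of abelian varieties.
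\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results}

A variety $X$ over a number field $K$ has the \emph{Hilbert property} if, for any finitely many covers $W_i\to X$ of degree greater than 1, the points of $X(K)$ that lift to none of the $W_i(K)$ are Zariski dense. For projective space this is Hilbert's irreducibility theorem. Corvaja and Zannier \cite{CZ} showed that a smooth projective variety with this property has no non-trivial unramified covers over $\bar K$. They proposed that this is the only obstruction once rational points are dense:

\begin{conjecture}[Corvaja--Zannier]\label{conj}
Let $X$ be a simply connected smooth projective variety over a number field $K$, whose rational points become Zariski dense over a finite extension. Then $X$ has the Hilbert property over a finite extension of $K$.
\end{conjecture}

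Finite quotients of abelian varieties are a natural test for the conjecture, since the density hypothesis is automatic for them. We prove it in the following cases.

\begin{theorem}[=Theorem \ref{thm:main}]\label{thm:intromain}
Let $X$ be a smooth projective variety over a number field $K$ that is birational over $\bar K$ to the quotient of an abelian variety by a finite group. Suppose that $X$ is
\begin{itemize}
\item simply connected, with trivial canonical bundle, or
\item rationally connected.
\end{itemize}
Then $X$ has the Hilbert property over a finite extension of $K$, and rational curves are Zariski dense in $X$.
\end{theorem}

\noindent There is no restriction on the dimension, on the group or on the abelian variety, and the group need not fix a point.

\begin{example}
The first case includes Beauville's generalised Kummer varieties \cite{Be} of every abelian surface, the rigid threefold obtained from the Jacobian of the Klein quartic and its automorphism of order 7 \cite{RY}, and the Calabi--Yau manifolds that Cynk and Hulek \cite{CH} construct from products of elliptic curves.
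\end{example}

For varieties with trivial canonical bundle, the known cases of Conjecture \ref{conj} rely on explicit geometry. The results on the Fermat quartic \cite{CZ}, and those of Demeio \cite{D2} and of Gvirtz-Chen and Mezzedimi \cite{GM}, use several elliptic fibrations. Demeio \cite{D1} treats certain quotients by solvable groups. The closest result to ours is due to Gvirtz-Chen and Huang \cite{GH}. They prove the Hilbert property for Kummer varieties of hyperelliptic Jacobians, using the rational curves that come from multiples of the hyperelliptic curve. A general quotient comes with no such curve, and our main task is to construct one.

\subsection{Full curves}

\begin{definition}
Let a finite group $G$ act faithfully on a complex abelian variety $A$, with no element other than 1 acting as a translation. A \emph{full curve} for $(A,G)$ is a connected smooth projective curve $Y$ with a $G$-action such that $Y/G\simeq\PP^1$, together with an equivariant morphism $f:Y\to A$ for which $H_1(Y,\Z)\to H_1(A,\Z)$ is surjective.
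\end{definition}

Theorem \ref{thm:intromain} is deduced from an arithmetic statement and a geometric one. The arithmetic statement follows the strategy of \cite{GH}. It rests on the irreducibility theorem for abelian varieties of Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ}.

\begin{theorem}[=Theorem \ref{thm:criterion}]\label{thm:introcriterion}
Suppose that $(A,G)$ is defined over a number field $K\subset\C$ and has a full curve. Then $A/G$ has the Hilbert property over a finite extension of $K$, and rational curves are Zariski dense in $A/G$.
\end{theorem}

For the geometric statement, write $A=V/\Lambda$ and $A/G=V/\Gamma$, where $\Gamma$ is the group of affine maps of $V$ that lift elements of $G$. If $g\in\GL(V)$ has finite order and eigenvalues $e^{2\pi i\alpha_a}$ with $0\le\alpha_a<1$, its \emph{age} is $\sum_a\alpha_a$. We call $\gamma\in\Gamma$ \emph{junior} if $\gamma\ne1$, $\gamma$ has finite order, and its linear part has age at most 1.

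\begin{theorem}[=Theorem \ref{thm:existence}]\label{thm:introexistence}
If $\Gamma$ is generated by junior elements, then $(A,G)$ has a full curve.
\end{theorem}

\begin{remark}
Koll\'ar and Larsen \cite{KL} showed that $A/G$ is uniruled exactly when there is a junior element of age less than 1. Im and Larsen \cite{IL} showed that an element of age 1 gives at least one rational curve. A curve obtained from one element is not enough for us, since it lifts to the quotient of $A$ by a cyclic subgroup of $G$. Some hypothesis on ages is needed in Theorem \ref{thm:introexistence}: by Pirola \cite{Pi}, $A/\{\pm1\}$ contains no rational curve when $A$ is very general of dimension at least 3.
\end{remark}

\subsection{Overview}

In \S\ref{s:notation} we fix notation and reduce Theorem \ref{thm:introexistence} to the case when $\Gamma$ does not split as a product.

The proof of that theorem occupies \S\ref{s:paths}--\ref{s:periods}. A map $Y\to A$ comes from a $V$-valued holomorphic form $\omega$ on $Y$ with periods in $\Lambda$. We therefore let the $G$-cover $Y\to\PP^1$ and the equivariant form $\omega$ vary, and show that the periods fill out an open set, subject only to Riemann's bilinear relation. This is an instance of Green's density criterion (\cite{V} \S5.3.4), in the spirit of Colombo and Pirola \cite{CP}.

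The work lies in checking the infinitesimal hypothesis of the criterion for an arbitrary group. In \S\ref{s:degenerate} we degenerate $Y$ to a union of lines and cyclic covers. This turns the hypothesis into a question about polygons in $V$, which is answered in \S\ref{s:paths}. In \S\ref{s:periods} we find a point of the open set whose periods generate exactly $\Lambda$. We need equality here, and not just finite index, so that a single number field works for all covers of $A/G$.

In \S\ref{s:global} we prove Theorems \ref{thm:introcriterion} and \ref{thm:intromain}.

\section{Notation and background}\label{s:notation}

\subsection{General notation}

A \emph{cover} is a finite surjective morphism of normal integral varieties. The Hilbert property is a birational invariant. Dividing $A$ by the translations in $G$ changes neither $A/G$ nor $\Gamma$, so we always assume that there are none. Then $G=\Gamma/\Lambda$ is the group of linear parts of $\Gamma$. We assume that $V\neq0$ and fix a $G$-invariant polarisation, which makes $V$ a Hermitian space. We write

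\medskip
\begin{tabular}{ll}
$V^*$ & the complex dual of $V$\\
$\Lambda^\vee$, $U$ & $\Hom(\Lambda,\Z)$ and $\Hom(\Lambda,\Q)$\\
$\cJ$ & the set of linear parts of junior elements of $\Gamma$\\
$V^g$, $V_g$ & the fixed space of $g$ and its orthogonal complement $(1-g)V$\\
$\pi_g$ & the orthogonal projection to $V_g$\\
$V_g^*$ & the elements of $V^*$ that vanish on $V^g$
\end{tabular}
\medskip

\noindent An \emph{invariant 2-form} is a $G$-invariant alternating $\C$-bilinear form on $V$.

\subsection{Results from the literature}

\begin{theorem}[\cite{CDJLZ} Thm.\ 1.3]\label{thm:cdjlz}
Let $A$ be an abelian variety over a finitely generated field $k$ of characteristic 0, let $\Omega\subset A(k)$ be a Zariski dense subgroup, and let $W_i\to A$ be finitely many ramified covers. Then the points of $\Omega$ that lift to none of the $W_i(k)$ are Zariski dense in $A$.
\end{theorem}

\begin{theorem}[Koll\'ar \cite{K}]\label{thm:kollar}
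Let $X^\circ$ be a non-empty open subset of a smooth projective rationally connected variety over $\C$. There is a morphism from an open subset of $\PP^1$ to $X^\circ$ that is surjective on \'etale fundamental groups.
\end{theorem}

\subsection{Products}

We call $g,h\in\cJ$ \emph{adjacent} if $V_g$ is not orthogonal to $V_h$. This makes $\cJ$ a graph.

\begin{lemma}\label{lem:product}
Suppose that $\Gamma$ is generated by junior elements. Then $V^G=0$ and $V=\sum_{g\in\cJ}V_g$. Moreover, it suffices to prove Theorem \ref{thm:introexistence} when $\cJ$ is connected.
\end{lemma}

\begin{proof}
An element of finite order with linear part $g$ has the form $x\mapsto gx+a$ with $a\in V_g$. Hence $\Gamma$ acts trivially on $V/\sum V_g$. This space is therefore 0, which gives the first claim.

Suppose that $\cJ=\cJ_1\sqcup\cJ_2$ with no edges between the two parts, and let $V_i=\sum_{g\in\cJ_i}V_g$. The same observation shows that $\Gamma=\Gamma_1\times\Gamma_2$, where $\Gamma_i$ acts on $V_i$ and is generated by junior elements. So $(A,G)$ is a product of two pairs $(A_i,G_i)$.

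An equivariant map $Y\to A$ with $Y/G\simeq\PP^1$ is a full curve exactly when the $\Gamma$-cover $Y\times_AV\to\PP^1$ is connected. Take full curves $Y_i$ for the two factors. Identify their quotients with $\PP^1$ so that the branch loci $D_1,D_2$ are disjoint, and set $Y=Y_1\times_{\PP^1}Y_2$. The loops around $D_1$ normally generate $\pi_1(\PP^1\setminus D_1)$ and have trivial image in $\Gamma_2$. So the monodromy of $Y\times_AV$ contains $\Gamma_1$, and likewise $\Gamma_2$. Thus $Y$ is a full curve, and the lemma follows by induction on $\dim V$.
\end{proof}

In \S\ref{s:paths}--\ref{s:periods} we assume that $\Gamma$ is generated by junior elements and that $\cJ$ is connected.

\section{Paths}\label{s:paths}

\subsection{Transport along a path}

\begin{definition}
A \emph{step} is a triple $(g,v,\xi)$ with $g\in\cJ$, $0\ne v\in V_g$ and $\xi\in V_g^*$, such that
\begin{itemize}
\item $\xi=0$, if $\age g<1$;
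\item $\xi\ne0$ and $\xi(v)=0$, if $\age g=1$.
\end{itemize}
Note that $\dim V_g\ge2$ in the second case. For a sequence of steps $(g_j,v_j,\xi_j)_{1\le j\le l}$, put $S_j=v_1+\dots+v_j$. The sequence is a \emph{path}, with \emph{endpoint} $S_l$, if $\xi_j(S_{j-1})\ne0$ whenever $j\ge2$ and $\xi_j\ne0$.

A \emph{transport} along a path $P$ is a sequence $\Xi_0=0,\Xi_1,\dots,\Xi_l$ in $V^*$ with
$$
\Xi_j-\Xi_{j-1}\in\C\xi_j,\qquad \Xi_j(S_j)=0\qquad\text{for all }j.
$$
We write $\ell(P)\subset V^*$ for the space of last terms $\Xi_l$ of transports.
\end{definition}

Suppose that $\xi(v)=0$ and $\xi(S)\ne0$. For each $\Xi$ with $\Xi(S)=0$ there is a unique $\Xi'\in\Xi+\C\xi$ with $\Xi'(S+v)=0$, and $\Xi\mapsto\Xi'$ is linear and injective. Consequently a transport is determined by its last term, and $\dim\ell(P)\le1$. If all the steps have age 1, then $\ell(P)$ is a line and the endpoint of $P$ is non-zero.

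\begin{lemma}\label{lem:prolong}
Let $M\ge1$. A path with endpoint $S\ne0$ can be prolonged, by steps that depend only on $S$, to a path in which each $g\in\cJ$ occurs at least $M$ times. The possible endpoints are Zariski dense in $V$.
\end{lemma}

\begin{proof}
List the elements of $\cJ$, each $M$ times, as $g_1,g_2,\dots$. Do this so that $\pi_{g_1}S\ne0$ and each later element is equal or adjacent to an earlier one. Take general vectors $v_j\in V_{g_j}$. Then $\pi_{g_j}(S+v_1+\dots+v_{j-1})$ is non-zero, and is not proportional to $v_j$ if $\dim V_{g_j}\ge2$. So suitable $\xi_j$ exist. The endpoints are dense because $\sum V_g=V$.
\end{proof}

\subsection{Dependence on the path}

\begin{proposition}\label{prop:paths}
Suppose that there is no non-zero invariant 2-form, and let $M\ge1$. There are paths $P,P'$ with the same endpoint such that each $g\in\cJ$ occurs at least $M$ times in $P$, and $\ell(P)\cap\ell(P')=0$.
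\end{proposition}

\begin{proof}
A path whose first step has age less than 1 has $\ell(P)=0$. So by Lemma \ref{lem:prolong} we may assume that all elements of $\cJ$ have age 1. It then suffices to find any two paths with the same endpoint and different lines $\ell$, as the lines stay different when both paths are prolonged by the same steps. Suppose, for a contradiction, that $\ell(P)$ depends only on the endpoint of $P$.

\smallskip\noindent\underline{Step 1: $\dim V_g=2$ for all $g\in\cJ$.}
Take a step $(g,u,\xi_1)$ and a vector $v\in V_g$ with $\xi_1(v)\ne0$. We can append $(g,v,\xi)$ for any $\xi\in V_g^*$ with $\xi(v)=0$ and $\xi(u)=1$. This transports $\xi_1$ to $\xi_1-\xi_1(v)\xi$. If $\dim V_g\ge3$, two choices of $\xi$ give distinct results with the same non-zero value at $v$. These span different lines.

\smallskip\noindent\underline{Step 2: a constraint on $\ell(P)$.}
Let $P$ have endpoint $S$, and let $\Xi\in\ell(P)$. We claim that
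\begin{equation}\label{eq:star}
\Xi(\pi_gS)=0\qquad\text{for all }g\in\cJ.
\end{equation}
If not, put $u=\pi_gS$, scale so that $\Xi(u)=1$, and complete $u$ to a basis $u,u'$ of $V_g$ with $\Xi(u')=0$. Append three steps with the element $g$ that move the $V_g$-component of the endpoint around the triangle
$$
u\ \to\ u'\ \to\ -u-u'\ \to\ u.
$$
Consecutive vertices are linearly independent, so this gives a path. Each step preserves the value of $\Xi$ on the edge being traversed. It also preserves $\Xi|_{V^g}$ and the $V^g$-component of the endpoint, so $\Xi$ always takes the value 1 at the current vertex. Hence the pair $(\Xi(u),\Xi(u'))$ changes as
$$
(1,0)\ \to\ (2,1)\ \to\ (-6,5)\ \to\ (1,-9).
$$
We have returned to $S$ with a different line, which proves \eqref{eq:star}.

\smallskip\noindent\underline{Step 3: adjacent planes.}
Let $\sigma_g$ be an alternating form on $V$ with radical $V^g$; it is unique up to scaling. Let $g,h$ be adjacent. The restrictions of $\sigma_g$ and $\sigma_h$ to $V_g\times V_h$ are non-zero, and we claim that they are proportional.

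For $u\in V_g$, apply \eqref{eq:star} to the one-step path $(g,u,\sigma_g(u,\cdot))$. This gives $\sigma_g(u,\pi_hu)=0$. Clearly also $\sigma_h(u,\pi_hu)=0$. So for general $u$, the linear forms $\sigma_g(u,\cdot)$ and $\sigma_h(u,\cdot)$ on the plane $V_h$ are linearly dependent. By symmetry the same holds in the other variable. If one of the two restrictions has rank 2, the claim follows because a matrix for which every vector is an eigenvector is scalar. If both have rank 1, they are products of linear forms with proportional factors, and the claim follows again.

\smallskip\noindent\underline{Step 4: an invariant 2-form.}
By Lemma \ref{lem:prolong} there is a path $P$ whose endpoint $S$ is general. Let $0\ne\Xi\in\ell(P)$. By \eqref{eq:star} there are $\tau_g\in\C\sigma_g$ such that $\Xi=\tau_g(S,\cdot)$ on $V_g$. They are not all zero.

For general $v\in V_h$ we may append the step $(h,v,\sigma_h(v,\cdot))$. It transports $\Xi$ to $\Xi+\tau_h(v,\cdot)$. So \eqref{eq:star} gives
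$$
\bigl(\Xi+\tau_h(v,\cdot)\bigr)(\pi_gS+\pi_gv)=0
$$
identically in $v\in V_h$. The part linear in $v$ reads $\tau_g(\pi_gS,v)=\tau_h(\pi_gS,v)$. If $g,h$ are adjacent, then by Step 3 and the generality of $S$,
$$
\tau_g=\tau_h\qquad\text{on }V_g\times V_h.
$$
The same holds if they are not adjacent, as both sides then vanish.

It follows that $\sigma(\sum_gu_g,v)=\sum_g\tau_g(u_g,v)$, for $u_g\in V_g$, is a well-defined non-zero alternating form on $V$. For $g\in\cJ$, the spaces $V_g$ and $V^g$ are orthogonal under $\sigma$. Moreover, $g$ has determinant 1 on the plane $V_g$, because its age is 1. So $g$ preserves $\sigma$. As $\cJ$ generates $G$, the form $\sigma$ is invariant, contrary to the hypothesis.
\end{proof}

\section{A degenerate cover}\label{s:degenerate}

For a curve $Y$ with a $G$-action and $\omega\in(H^0(Y,\Omega^1)\otimes V)^G$, contraction gives a map
$$
\mu_\omega:(H^0(Y,\Omega^1)\otimes V^*)^G\longrightarrow H^0(Y,(\Omega^1)^{\otimes2})^G,\qquad \eta\longmapsto\eta\cdot\omega .
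$$
In this section we construct a cover of $\PP^1$ on which $\mu_\omega$ has a small kernel.

\subsection{Cyclic covers}

Let $g\in\cJ$ have order $m$. Let $C$ be the smooth projective curve $w^m=r(t)$, where $r$ is monic and separable of degree $2m$, and let $g$ act by $w\mapsto e^{2\pi i/m}w$. The $m$ points above $t=\infty$ are permuted freely. Write $\infty_0$ for the one where $w/t^2=1$. We call a 1-form on $C$ with values in $V$ or $V^*$ \emph{allowed} if it is $g$-equivariant, has at most simple poles at these $m$ points, and is holomorphic elsewhere.

\begin{lemma}\label{lem:cyclic}
For every step $(g,v,\xi)$ there is an allowed $V$-valued form $\omega$ on $C$, with residue $-v$ at $\infty_0$, such that the residue at $\infty_0$ maps
$$
\{\text{allowed $V^*$-valued forms $\eta$ with }\eta\cdot\omega=0\}
$$
injectively to $\C\xi$.
\end{lemma}

\begin{proof}
Diagonalise $g$ on $V_g$, with eigenvalues $e^{2\pi i\alpha_a}$ for $1\le a\le b$, and put $k_a=2m\alpha_a$. The components of an allowed form on which $g$ acts trivially are zero, since they descend to forms on $\PP^1$ with at most one simple pole. The other components of allowed forms are exactly
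$$
\omega_a=p_a(t)\,w^{m\alpha_a}\frac{dt}{r(t)},\qquad \eta_a=q_a(t)\,w^{-m\alpha_a}dt,
$$
for polynomials with $\deg p_a\le 2m-k_a-1$ and $\deg q_a\le k_a-1$. The residues at $\infty_0$ are minus the coefficients in these top degrees, and $\eta\cdot\omega=(\sum p_aq_a)\,dt^2/r$.

Suppose first that $\age g=1$, so that $\sum k_a=2m$. We choose the $p_a$ in Hilbert--Burch form. Take a $b\times(b-1)$ polynomial matrix $R(t)$ whose entries in row $a$ have degree at most $k_a-1$ in the first column and at most $k_a$ in the others. We require that
\begin{itemize}
\item the matrix $R_\infty$ of top coefficients has first column $\xi$, and its columns span the annihilator of $v$;
\item $R(t)$ has rank $b-1$ for every $t\in\C$.
\end{itemize}
This is possible. Indeed, every $k_a\ge2$, so the first condition leaves the constant terms free, and the matrices of rank less than $b-1$ have codimension 2.

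Let the $p_a$ be the signed maximal minors of $R$. They have degree at most $2m-k_a-1$, and after scaling, their top coefficients form the vector $v$. Every polynomial solution of $\sum p_aq_a=0$ is $q=R(t)y(t)$ for a polynomial vector $y$. Suppose that $\deg q_a\le k_a-1$. Divide row $a$ by $t^{k_a}$ and let $t\to\infty$. As $R_\infty$ is injective, we get $(y_1/t,y_2,\dots,y_{b-1})=O(1/t)$. So $q$ is a constant multiple of the first column of $R$, as required.

If $\age g<1$, add an index $0$ with $k_0=2m-\sum k_a\ge2$. Apply the same construction to the vectors $(0,v)$ and $(1,0,\dots,0)$ in place of $v$ and $\xi$, and discard $p_0$. A solution $\eta$ gives a multiple of the first column with $q_0=0$. Hence $\eta=0$.
\end{proof}

\subsection{Glueing}

Let $Y$ be a connected smooth curve of genus at least 2 with a faithful $G$-action. Write $\Pi$ for the group of lifts of elements of $G$ to its universal cover, so that $\Pi/\pi_1(Y)=G$. Set
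$$
H=H^1(Y,V)^G=\Hom_G(U_\R,H^1(Y,\R)),\qquad H_\Z=\Hom_G(\Lambda^\vee,H^1(Y,\Z)).
$$
Then $H_\Z$ is a lattice in the complex vector space $H$. A homomorphism from $\Pi$ to the affine group of $V$, with linear part $\Pi\to G$, has a \emph{class} in $H$, namely its restriction to $\pi_1(Y)$. The class lies in $H_\Z$ if the homomorphism has values in $\Gamma$.

\begin{proposition}\label{prop:cover}
There is such a curve $Y$, with $Y/G\simeq\PP^1$, for which the following hold.
\begin{enumerate}
\item For some $\omega$ we have $\dim\ker\mu_\omega\le1$, and $\ker\mu_\omega=0$ if there is no non-zero invariant 2-form.
\item There is a $G$-stable isotropic subspace $L\subset H^1(Y,\Q)$ that contains a copy of $U^{\oplus3}$.
\item There is a surjection $\varphi_0:\Pi\to\Gamma$ lifting $\Pi\to G$, whose class $\lambda_0$ satisfies $\lambda_0(U)\subset L$.
\end{enumerate}
\end{proposition}

\begin{proof}
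Fix a large $M$. If there is no non-zero invariant 2-form, take $P,P'$ as in Proposition \ref{prop:paths}. Otherwise let $P=P'$ be any path in which each $g\in\cJ$ occurs at least $M$ times. Follow the $l$ steps of $P$ by those of $P'$, in reverse order and with their vectors negated. This gives steps $(g_j,v_j,\xi_j)_{1\le j\le k}$ with $S_k=0$. Let $C_j$ and $\omega_j$ be the corresponding curves and forms of Lemma \ref{lem:cyclic}.

Let $B$ be a chain of $k-2$ projective lines, with marked points $x_1,\dots,x_k$ placed in order: two on each end component and one on each of the others. Form a nodal curve $Y_0$ from
$$
(G\times B)\ \sqcup\ \coprod_j\, G\times_{\langle g_j\rangle}C_j
$$
by glueing $(h,x_j)$ to $(h,\infty_0)$ for all $h\in G$. It is connected, because the $g_j$ generate $G$, and $Y_0/G$ is a tree of lines. The group permutes the nodes freely, so we can smooth them equivariantly. Let $Y$ be a nearby smooth fibre. Then $Y/G\simeq\PP^1$, and $Y$ has genus at least 2 as each $C_j$ has positive genus.

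(1) Since $\sum v_j=0$, there is a unique $V$-valued logarithmic form on $B$ with residue $v_j$ at $x_j$ and opposite residues on the two branches of each node. Together with the $\omega_j$, it defines an equivariant $V$-valued section $\omega$ of the dualising sheaf of $Y_0$.

Let $\eta$ be an equivariant $V^*$-valued section with $\eta\cdot\omega=0$. By Lemma \ref{lem:cyclic}, its residue at $x_j\in B$ lies in $\C\xi_j$, and these residues determine $\eta$. Let $\Xi_j$ be the sum of the first $j$ of them, so that $\Xi_k=0$. At the node that separates $C_1,\dots,C_j$ from $C_{j+1},\dots,C_k$, the coefficient of the double pole of $\eta\cdot\omega$ is $\Xi_j(S_j)$. So this number is zero. Hence $(\Xi_j)_{j\le l}$ is a transport along $P$, and $(\Xi_{k-j})_{j\le k-l}$ is a transport along $P'$. Both end in $\Xi_l$, so $\eta\mapsto\Xi_l$ is an injection into $\ell(P)\cap\ell(P')$.

This proves the bound on $Y_0$. The equivariant sections of the dualising sheaf form vector bundles over the base of the smoothing. So $\omega$ extends to nearby fibres, and the bound holds on $Y$ by semicontinuity.

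(2) The sphere $Y/G$ contains $k$ disjoint discs. The $j$th disc contains the branch points that come from $C_j$. Each has monodromy $g_j$, and their number is twice the order of $g_j$. Sending the loops around them to the generator of the $j$th factor gives a surjection
$$
\Pi\longrightarrow\Pi_0=\langle g_1\rangle*\dots*\langle g_k\rangle
$$
through which $\Pi\to G$ factors. The kernel $\Phi$ of $\Pi_0\to G$ is free. It is the fundamental group of the graph with vertices $G\sqcup\coprod_jG/\langle g_j\rangle$ and edges $G\times\{1,\dots,k\}$.

Let $L$ be the image of the injection $H^1(\Phi,\Q)\to H^1(Y,\Q)$. It is isotropic because $H^2(\Phi,\Q)=0$. Counting edges and vertices, a non-trivial irreducible complex representation $\rho$ of $G$ occurs in $L_\C$ with multiplicity
$$
\sum_j\codim\rho^{g_j}-\dim\rho\ \ge\ M-\dim\rho.
$$
As $U^G=0$, this gives (2) when $M$ is large.

(3) The group $\Gamma$ is generated by finitely many junior elements. So for large $M$ we can choose lifts $\gamma_j\in\Gamma$ of the $g_j$ that have finite order and generate $\Gamma$. Each $\gamma_j$ has the same order as $g_j$, so they define a surjection $\Pi_0\to\Gamma$. Take $\varphi_0$ to be its composite with $\Pi\to\Pi_0$.
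\end{proof}

\section{Periods}\label{s:periods}

We keep $Y$, $L$ and $\lambda_0$ from Proposition \ref{prop:cover}, and put $N=|G|$. Call $\lambda\in H_\Z$ \emph{primitive} if $\lambda:\Lambda^\vee\to H^1(Y,\Z)$ is injective modulo every prime. Equivalently, the corresponding map $H_1(Y,\Z)\to\Lambda$ is surjective. For example, $\lambda_0$ is primitive.

Let $T$ be a small ball in the $G$-fixed locus of the Kuranishi space of $Y$. It has tangent space $H^1(Y,T_Y)^G$, and parametrises $G$-curves $Y_s$ with $Y_s/G\simeq\PP^1$. We use the same $\Pi$ and $H$ for all of them. The spaces
$$
F_s=(H^0(Y_s,\Omega^1)\otimes V)^G\subset H
$$
form a holomorphic vector bundle $\mathcal F$ over $T$, with a natural map $\beta:\mathcal F\to H$. The image of $\beta$ is stable under scaling.

\begin{lemma}\label{lem:integrate}
If some $F_s$ contains a primitive element $\lambda$ of $\lambda_0+NH_\Z$, then $(A,G)$ has a full curve.
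\end{lemma}

\begin{proof}
The homomorphisms $\Pi\to\Gamma$ that lift $\Pi\to G$ are the translates of $\varphi_0$ by cocycles in $Z^1(\Pi,\Lambda)$. The cokernel of $H^1(\Pi,\Lambda)\to H_\Z$ embeds in $H^2(G,\Lambda)$, so it is killed by $N$. Hence $\lambda$ is the class of such a homomorphism $\varphi$.

Integrate the holomorphic form that represents $\lambda$. This gives a holomorphic map from the universal cover of $Y_s$ to $V$, equivariant for an affine action of $\Pi$ with class $\lambda$. Since $H^1(\Pi,V)=H$, this action is conjugate to $\varphi$ by a translation. After adding a constant, the map therefore descends to a $G$-equivariant morphism $Y_s\to A$. It is surjective on $H_1$ because $\lambda$ is primitive.
\end{proof}

\subsection{Real periods}

For $\lambda,\lambda'\in H$, define $G$-invariant bilinear forms on $U_\R$ by
$$
\langle\lambda,\lambda'\rangle(u,u')=\int_Y\lambda(u)\cup\lambda'(u'),\qquad c(\lambda)=\langle\lambda,\lambda\rangle .
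$$
The form $c(\lambda)$ is alternating, and $c(\lambda_0)=0$. Identify $V^*$ with $U_\R$ by $\xi\mapsto\operatorname{Re}\xi$. The polarisation gives a $G$-invariant positive Hermitian form on $V^*$. Its imaginary part $\theta$ is a non-degenerate rational alternating form on $U$.

\begin{lemma}\label{lem:open}
There is a point $\lambda_\infty\in H$ with an open neighbourhood $\cN$ such that
\begin{enumerate}
\item $c(\lambda_\infty)=\theta$, and $\langle\lambda_0,\lambda_\infty\rangle$ is non-degenerate;
\item every $\lambda\in\cN$ with $c(\lambda)\in\R\theta$ lies in the image of $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F$ for the fibre of $\mathcal F$ at $Y$. The subspace $\lambda_0(U_\R)$ is real and isotropic, so the pairing of a holomorphic 1-form with it can be prescribed arbitrarily. Tensoring with $V$ and taking invariants, every invariant bilinear form on $U_\R$ equals $\langle\lambda_0,\omega\rangle$ for some $\omega\in F$. So a general $\omega\in F$ has $\langle\lambda_0,\omega\rangle$ non-degenerate, and also satisfies Proposition \ref{prop:cover}(1). In particular, $\xi\circ\omega\ne0$ for all non-zero $\xi\in V^*$.

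The form $c(\omega)$ is the imaginary part of the invariant positive Hermitian form $\frac i2\int\xi\omega\wedge\overline{\xi'\omega}$ on $V^*$. Any two such Hermitian forms differ by a $G$-equivariant automorphism of $V$. Composing $\omega$ with one, we may assume that $c(\omega)=\theta$, without affecting the other properties. Let $\lambda_\infty$ be the class of $\omega$.

It remains to prove (2). The image of $d\beta$ at $\omega$ contains $F$. Modulo $F$, it is the image of the cup product with $\omega$,
$$
H^1(Y,T_Y)^G\longrightarrow(H^1(Y,\mathcal O)\otimes V)^G=H/F.
$$
This map is Serre dual to $\mu_\omega$, so $d\beta$ has corank $\dim\ker\mu_\omega$. If there is no non-zero invariant 2-form, then $\beta$ is a submersion at $\omega$, and we are done.

Otherwise let $\sigma\neq0$ be an invariant 2-form, and consider the complex quadratic form $Q(\lambda)=\int_Y\sigma(\lambda\cup\lambda)$ on $H$. It vanishes on classes of holomorphic forms, so $\beta$ maps to the quadric $Q=0$. The holomorphic form $\sigma(\omega,\cdot)$ is non-zero, so by Poincar\'e duality the quadric is smooth at $\lambda_\infty$. As $d\beta$ has corank at most 1, the image of $\beta$ contains a neighbourhood of $\lambda_\infty$ in the quadric. Finally, $Q(\lambda)$ is a linear function of $c(\lambda)$, and this function vanishes at $c(\lambda_\infty)=\theta$. So $c(\lambda)\in\R\theta$ implies $Q(\lambda)=0$.
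\end{proof}

\subsection{Integral periods}

\begin{lemma}\label{lem:integral}
There is a $\lambda_1\in\lambda_0+NH_\Z$ such that $c(\lambda_1)\in\Q^\times\theta$ and some positive multiple of $\lambda_1$ lies in $\cN$.
\end{lemma}

\begin{proof}
Consider pairs $(\lambda,t)$ in the affine space $H_\Q\times\Q$ for which $\langle\lambda_0,\lambda\rangle$ is non-degenerate. For each of them there is a unique $a\in\End_G(U)$ with
$$
\langle\lambda_0a,\lambda\rangle=\tfrac12\bigl(t\theta-c(\lambda)\bigr).
$$
Put $\psi(\lambda,t)=\lambda+\lambda_0a$. The right-hand side above is alternating and $c(\lambda_0a)=0$, so $c(\psi(\lambda,t))=t\theta$. The map $\psi$ is a rational map over $\Q$, and $\psi(\lambda_\infty,1)=\lambda_\infty$.

As $\lambda_0$ is injective, there is a $\lambda'\in H_\Q$ with $\langle\lambda_0,\lambda'\rangle=\theta$. For $\epsilon\ne0$, the map $\psi$ is defined at $(\lambda_0+\epsilon\lambda',2\epsilon)$. There $a$ is determined by $\theta(a\,\cdot,\cdot)=-\frac\epsilon2c(\lambda')$. So if $\epsilon$ is a high power of $N$, the value of $\psi$ at this point lies in $\lambda_0+NH_\Z\otimes\Z_p$ for all $p\mid N$.

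By weak approximation, choose a rational pair $(\lambda,t)$ that is close to this point at all $p\mid N$ and close to $(\lambda_\infty,1)$ at the real place. Then $t\neq0$, and $\psi(\lambda,t)$ lies in $\cN$ and in $\lambda_0+NH_\Z\otimes\Z_p$ for all $p\mid N$. Multiply it by a positive integer that is $1\bmod N$ and clears its denominators.
\end{proof}

\begin{theorem}\label{thm:existence}
If $\Gamma$ is generated by junior elements, then $(A,G)$ has a full curve.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:product} we may assume that $\cJ$ is connected. We modify the class $\lambda_1$ of Lemma \ref{lem:integral} to make it primitive.

Let $L_1=L\cap\lambda_1(U)^\perp$. The quotient $L/L_1$ embeds in the dual of $U$, which is isomorphic to $U$. So $L_1$ contains $U^{\oplus2}$. Also $L_1\cap\lambda_1(U)=0$, because $c(\lambda_1)$ is non-degenerate. Put
$$
L_{1,\Z}=L_1\cap H^1(Y,\Z),\qquad \mathcal M=\Hom_G(\Lambda^\vee,L_{1,\Z})\subset H_\Z.
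$$
For $p\nmid N$, representations of $G$ modulo $p$ are semisimple. So $\Lambda^\vee/p$ embeds in $L_{1,\Z}/p$, and the embedding lifts to $\mathcal M$.

Choose an injective $\lambda_2\in\mathcal M$. It is injective modulo all but finitely many primes. By the Chinese remainder theorem, we can choose $\lambda_3\in\mathcal M$ that is injective modulo each of the exceptional primes not dividing $N$. Congruence classes are Zariski dense in $\mathcal M_\Q$, so we can also arrange that $\lambda_2\oplus\lambda_3$ is injective. Then
$$
\lambda_1\oplus\lambda_2\oplus\lambda_3:(\Lambda^\vee)^{\oplus3}\longrightarrow H^1(Y,\Z)
$$
is injective. Let $\Sigma$ be the finite set of primes $p\nmid N$ modulo which it is not injective.

Choose integers $(a_1,a_2,a_3)$ with no common factor that are congruent to
\begin{itemize}
\item $(1,0,0)$ modulo $N$;
\item $(0,1,0)$ modulo those $p\in\Sigma$ at which $\lambda_2$ is injective;
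\item $(0,0,1)$ modulo the other $p\in\Sigma$.
\end{itemize}
We may fix non-zero $a_2,a_3$ and then take $a_1$ arbitrarily large. The class $\lambda=a_1\lambda_1+a_2\lambda_2+a_3\lambda_3$ lies in $\lambda_0+NH_\Z$. It is injective modulo the primes dividing $N$ and those in $\Sigma$ by the congruences. It is injective modulo all other primes because the $a_i$ have no common factor. So $\lambda$ is primitive.

The space $L_1$ is isotropic and orthogonal to $\lambda_1(U)$, so $c(\lambda)=a_1^2\,c(\lambda_1)\in\Q\theta$. For large $a_1$, a positive multiple of $\lambda$ lies in $\cN$. By Lemma \ref{lem:open}, $\lambda$ lies in some $F_s$, and Lemma \ref{lem:integrate} applies.
\end{proof}

\section{Global results}\label{s:global}

\begin{theorem}\label{thm:criterion}
Suppose that $(A,G)$ is defined over a number field $K\subset\C$ and has a full curve. Then $A/G$ has the Hilbert property over a finite extension of $K$, and rational curves are Zariski dense in $A/G$.
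\end{theorem}

\begin{proof}
Spread the full curve out to a smooth proper family over a connected variety over $\bar K$. Surjectivity on $H_1$ is constant in the family, so there is a full curve $f:Y\to A$ over $\bar K$.

The group $A(\bar K)/\text{torsion}$ is uniquely divisible, so its first $G$-cohomology vanishes. We can therefore move the origin so that the translation parts of all elements of $G$ are killed by an integer $e\ge2$. Enlarge $K$ so that all these data are defined over $K$ and $Y/G\simeq\PP^1_K$. We show that $X=A/G$ has the Hilbert property over this field.

For $m\equiv1\bmod e$, multiplication by $m$ commutes with $G$. So $mf$ induces a morphism $f_m:\PP^1_K\to X$. Regard $f$ as a point of $A(K(Y))$. As $f(Y)$ lies in no translate of a proper abelian subvariety, the group $\Z f$ is Zariski dense, and so are its cosets of finite index. In particular, the rational curves $f_m(\PP^1)$ are Zariski dense in $X$.

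Let $W_i\to X$ be finitely many covers of degree greater than 1, and let $Z\subsetneq X$ be closed. We may assume that the $W_i$ are geometrically integral, since otherwise they have no $K$-points. Enlarge $Z$ so that $A$ and all the $W_i$ are \'etale over $X\setminus Z$. By Hilbert's irreducibility theorem for $\PP^1$, it suffices to find $m$ such that the point $f_m\in X(K(t))$ lies outside $Z$ and lifts to none of the $W_i(K(t))$.

Let $W_{ij}\to A$ be the covers given by the geometric components of $W_i\times_XA$ over $X\setminus Z$. Choose a finite extension $K'/K$ over which they are defined, and put $k=K'(Y)$. Choose $n$ so that, over $\bar K$, multiplication by $n$ on $A$ factors through each unramified $W_{ij}$.

Pull back the ramified $W_{ij}$ along the \'etale map $x\mapsto f+enx$ of $A_k$. All components of the pullbacks are again ramified. Apply Theorem \ref{thm:cdjlz} to these components and the group $\Z f$. We obtain $m\equiv1\bmod en$ such that $mf$ does not lie above $Z$ and lifts to no $k$-point of a ramified $W_{ij}$. This deals with every $W_i$ for which all the $W_{ij}$ are ramified.

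Suppose instead that some $W_{ij}$ is unramified. Over $\bar K$, the composite
$$
A\xrightarrow{\ n\ }A\longrightarrow X
$$
then factors through $W_i$. The fibre of $A\to X$ over $f_m\in X(\bar K(t))$ is the generic point of $Y_{\bar K}$. Since $f$ is full and $m$ is prime to $n$, the map $mf$ induces a surjection $H_1(Y,\Z)\to\Lambda/n\Lambda$. So the fibre of the composite over $f_m$ is connected. Hence the fibre of $W_i$ is connected as well. It is \'etale of degree greater than 1, so it has no rational point.
\end{proof}

\begin{lemma}\label{lem:junior}
Suppose that $A/G$ is birational to a simply connected complex projective manifold $X$ with trivial canonical bundle. Then $\Gamma$ is generated by junior elements.
\end{lemma}

\begin{proof}
Identify a dense open set $X^\circ\subset X$ with an open subset of $A/G$ over which $V\to A/G$ is unramified. Its preimage in $V$ is connected, so $\pi_1(X^\circ)\to\Gamma$ is surjective. As $X$ is simply connected, $\pi_1(X^\circ)$ is generated by conjugates of small loops around the prime divisors $D\subset X\setminus X^\circ$. It suffices to show that the image $\gamma$ of such a loop is trivial or junior.

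The map $X\dashrightarrow A/G$ is a morphism near a general point $x\in D$. So $\gamma$ fixes a point of $V$ above the image of $x$, and has finite order. Take coordinates $z_a$ centred at that point in which $\gamma$ is diagonal, with eigenvalues $e^{2\pi i\alpha_a}$. Let $t$ be a local equation for $D$. The multivalued lift of $X\dashrightarrow A/G$ to $V$ is bounded near $x$ and has monodromy $\gamma$. So it is given by $z_a=t^{\alpha_a}h_a$ with $h_a$ holomorphic. Therefore $\bigwedge_a dz_a$ is $t^{\sum\alpha_a-1}$ times a holomorphic form near $x$.

On the other hand, a nowhere vanishing top form on $X$ pulls back to a holomorphic top form on $A$, that is, to a constant multiple of $\bigwedge_a dz_a$. As it does not vanish along $D$, we get $\sum\alpha_a\le1$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety over a number field $K$ that is birational over $\bar K$ to the quotient of an abelian variety by a finite group. Suppose that $X$ is
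\begin{itemize}
\item simply connected, with trivial canonical bundle, or
\item rationally connected.
\end{itemize}
Then $X$ has the Hilbert property over a finite extension of $K$, and rational curves are Zariski dense in $X$.
\end{theorem}

\begin{proof}
After enlarging $K$, the variety $X$ is $K$-birational to $A/G$. Both conclusions are birational invariants, so by Theorem \ref{thm:criterion} it suffices to find a full curve. In the first case one exists by Lemma \ref{lem:junior} and Theorem \ref{thm:existence}.

In the second case, apply Theorem \ref{thm:kollar} to a common open subset of $X$ and $A/G$ over which $A$ is \'etale. Pulling back $A\to A/G$ gives a connected $G$-cover $Y\to\PP^1$ with an equivariant map to $A$. Its further pullback along multiplication by $n$ is connected for every $n$. So $H_1(Y,\Z)\to\Lambda/n\Lambda$ is surjective for every $n$, and $Y$ is a full curve.
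\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem{CP} E. Colombo, G. P. Pirola, \emph{Some density results for curves with non-simple Jacobians}, Math. Ann. 288 (1990).

\bibitem{CDJLZ} P. Corvaja, J. L. Demeio, A. Javanpeykar, D. Lombardo, U. Zannier, \emph{On the distribution of rational points on ramified covers of abelian varieties}, Compos. Math. 158 (2022).

\bibitem{CZ} P. Corvaja, U. Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. 286 (2017).

\bibitem{CH} S. Cynk, K. Hulek, \emph{Higher-dimensional modular Calabi--Yau manifolds}, Canad. Math. Bull. 50 (2007).

\bibitem{D1} J. L. Demeio, \emph{Non-rational varieties with the Hilbert property}, Int. J. Number Theory 16 (2020).

\bibitem{D2} J. L. Demeio, \emph{Elliptic fibrations and the Hilbert property}, Int. Math. Res. Not. (2021).

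\bibitem{GH} D. Gvirtz-Chen, Z. Huang, \emph{Rational curves and the Hilbert property on Jacobian Kummer varieties}, arXiv preprint (2022).

\bibitem{GM} D. Gvirtz-Chen, G. Mezzedimi, \emph{A Hilbert irreducibility theorem for Enriques surfaces}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem{IL} B.-H. Im, M. Larsen, \emph{Rational curves on quotients of abelian varieties by finite groups}, Math. Res. Lett. 22 (2015).

\bibitem{K} J. Koll\'ar, \emph{Fundamental groups of rationally connected varieties}, Michigan Math. J. 48 (2000).

\bibitem{KL} J. Koll\'ar, M. Larsen, \emph{Quotients of Calabi--Yau varieties}, in: Algebra, Arithmetic, and Geometry, Vol.\ II, Progr. Math. 270, Birkh\"auser, 2009.

\bibitem{Pi} G. P. Pirola, \emph{Curves on generic Kummer varieties}, Duke Math. J. 59 (1989).

\bibitem{RY} S.-S. Roan, S.-T. Yau, \emph{On Ricci flat 3-fold}, Acta Math. Sinica (N.S.) 3 (1987).

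\bibitem{V} C. Voisin, \emph{Hodge Theory and Complex Algebraic Geometry II}, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
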